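# Inhomogeneous sparse random matrices: singular value bounds at the Tracy–Widom scale and the spectrum at criticality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two results on random matrices with independent bounded entries and an arbitrary variance profile. The first is a nonasymptotic bound on both extreme singular values, with sharp leading terms and an error at the Tracy–Widom scale. It holds for all aspect ratios and all sparsities. The second determines the whole spectrum, including every outlier, down to the critical sparsity where degrees are of order $\log N$. Previous results at criticality assumed constant variances. As an application, we find the limit of the smallest singular value of the critical bipartite Erdős–Rényi graph for all values of the parameters.

## 1. Introduction

Let $X$ be an $n\times m$ matrix with independent centered entries, real or complex, with $|X_{ij}|\le K$. Put $s_{ij}=\mathbb E|X_{ij}|^2$ and suppose that
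$$c_-^2\le\sum_i s_{ij}\le c_+^2\quad\text{for all }j,\qquad \sum_j s_{ij}\le r^2\quad\text{for all }i,\qquad 0<r\le c_+ .$$
Write $\sigma_{\max}=\|X\|$, $\sigma_{\min}=\min_{|v|=1}|Xv|$, $N=n+m$ and $\eta=K\sqrt{\log N}$.

The main example is $X=(A-\mathbb EA)/\sqrt d$, where $A$ is the biadjacency matrix of an inhomogeneous random bipartite graph with maximal expected degree $d$. Then $K=d^{-1/2}$.

### 1.1 Previous results

Normalize $c_+=1$. Building on [9], Dumitriu and Zhu [14] proved that with high probability
$$\sigma_{\max}\le 1+r+O\Big(\frac{\eta}{\sqrt{1\vee\log\eta}}\Big),\qquad \sigma_{\min}\ge\sqrt{(1-r)(c_-^2-r)}-O(\eta^{1/4}).\tag{1.1}$$
They assume polynomial sparsity and that $r$ is bounded below. For the second bound they also assume that $1-r$ and $c_-^2-r$ are bounded below. They ask for the right dependence on $\gamma=r^2$ when $\gamma\to0$.

The best other results we know are the following.

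* **General profiles.** The universality theorem of Brailovskaya and van Handel [10] gives $\sigma_{\min}\ge c_--r-O(d^{-1/6}\log^{2/3}N)$. Together with [6, 7], it locates the whole spectrum when $d\gg\log^4N$. Tropp [21] bounds $\sigma_{\max}$ by its Gaussian counterpart when $d\gg\log^2N$.
* **Error terms.** Latała, van Handel and Youssef [17] give $\sigma_{\max}\le(1+\epsilon)(c_++r)+C_\epsilon\eta$. Brailovskaya and van Handel [11] bound the upper tail of $\sigma_{\max}$ at the Tracy–Widom scale, for symmetric entries whose moments are dominated by Gaussian moments. They conjecture an extension to bounded entries, which would cover random graphs.
* **Critical sparsity.** When $d\asymp\log N$, outliers appear. For constant variances they were located by Alt, Ducatez and Knowles [2] and by Tikhomirov and Youssef [20]. Dumitriu, Wang, Wang and Zhu [13] treated rectangular matrices with constant variances, with extra assumptions at the lower edge. See [4, 12] for singular vectors.

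### 1.2 New results

**Theorem 1.** *There is a universal constant $C$ such that for all $t>0$,*
$$\mathbb P(\sigma_{\max}\ge c_++r+t)\le Cm\exp\Big(-\frac{t^{3/2}(r+t)^{1/2}}{CK^2}\Big).\tag{1.2}$$
*If $c_->r$ and $r'=\min(r,c_--r)$, then also*
$$\mathbb P(\sigma_{\min}\le c_--r-t)\le Cm\exp\Big(-\frac{t^{3/2}(r'+t)^{1/2}}{CK^2}\Big).\tag{1.3}$$

In particular, with probability $1-O(N^{-3})$, and also in expectation,
$$c_--r-C\min\Big(\eta,\frac{\eta^{4/3}}{r'^{1/3}}\Big)\le\sigma_{\min}\le\sigma_{\max}\le c_++r+C\min\Big(\eta,\frac{\eta^{4/3}}{r^{1/3}}\Big).$$

For $\eta\le1$, this improves both errors in (1.1) to $\eta^{4/3}$. It replaces the lower constant by the larger, sharp constant $c_--r$, and it removes the additional hypotheses. The error is $O(\eta)$ uniformly in $\gamma$, so nothing is lost as $\gamma\to0$.

Inequality (1.2) is the tail bound conjectured in [11], except that our prefactor is $m$ rather than $mK^2/r^2$. The scale $K^{4/3}r^{-1/3}$ is that of the true fluctuations for matrices of independent signs [15]. For $d\ll\log N$, the upper bound in (1.1) is already of optimal order, and we do not improve it.

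Our second theorem gives exact asymptotics for each variance profile. We state it for Hermitian matrices.

Let $H$ be an $N\times N$ Hermitian matrix with zero diagonal and independent centered entries above the diagonal, with $|H_{ij}|\le K$. Put $s_{ij}=\mathbb E|H_{ij}|^2$, $S=(s_{ij})$ and $s_*=\max s_{ij}$. We identify vectors with diagonal matrices. Let $M=a+H$, where $a\in[-1,1]^N$ is deterministic. Assume that, as $N\to\infty$,
$$\max_i\sum_js_{ij}\le1,\qquad K^2\log N=O(1),\qquad s_*\log N\to0.\tag{H}$$
For random graphs, (H) holds if $d\gtrsim\log N$ and the largest edge probability tends to $0$. It also holds for arbitrary edge probabilities if $d\gg\log N$.

By [1, Theorem 2.1], the Dyson equation
$$1/g_i(z)=z-a_i-(Sg(z))_i\qquad(\operatorname{Im}z>0)\tag{1.4}$$
has a unique solution with all $\operatorname{Im}g_i<0$. Moreover $g_i(z)=\int(z-t)^{-1}\mu_i(dt)$ for probability measures $\mu_i$ on $[-3,3]$, which are symmetric if $a=0$.

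Put $\Sigma=\bigcup_i\operatorname{supp}\mu_i$. For $x\in\mathbb R\setminus\Sigma$ define
$$\Phi_i(x)=x-a_i-\sum_j|H_{ij}|^2g_j(x),\qquad \mathcal Z=\{x\in\mathbb R\setminus\Sigma:\ \Phi_i(x)=0\text{ for some }i\}.$$
The function $\Phi_i$ depends on $H$ only through the moduli of the entries in row $i$. Let $d_{\rm H}$ denote Hausdorff distance.

**Theorem 2.** *Under* (H), *$d_{\rm H}(\operatorname{sp}M,\ \Sigma\cup\mathcal Z)\to0$ in probability. If moreover $K^2\log N\to0$, then $d_{\rm H}(\operatorname{sp}M,\Sigma)\to0$ in probability.*

No lower bound, regularity or irreducibility of $S$ is assumed, and the gaps of $\Sigma$ are covered.

The last condition in (H) cannot be weakened to $s_*\log N=O(1)$ (cf. [5]). Take a block diagonal matrix with blocks of size $d\sim\frac19\log N$ and entries $\pm d^{-1/2}$. Then $\Sigma\subset[-2,2]$, and $\mathcal Z=\emptyset$ because $\Phi_i=1/g_i$. But with high probability some block contains an all-positive clique of size $\lfloor\sqrt{\log N}\rfloor$, so $\|H\|\ge3-o(1)$.

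For a rectangular matrix, (1.4) becomes
$$1/h_j(\lambda)=\lambda-\sum_is_{ij}u_i(\lambda),\qquad 1/u_i(\lambda)=1-\sum_js_{ij}h_j(\lambda),\tag{1.5}$$
with $h_j(\lambda)=\int(\lambda-t)^{-1}\nu_j(dt)$; see Section 8. Let $\Sigma_X=\bigcup_{j\le m}\operatorname{supp}\nu_j$. Let $\mathcal Z_X$ be the set of $\lambda\in[0,\infty)\setminus\Sigma_X$ such that
$$\sum_i|X_{ij}|^2u_i(\lambda)=\lambda\ \text{ for some column }j,\quad\text{or}\quad\sum_j|X_{ij}|^2h_j(\lambda)=1\ \text{ for some row }i.$$

**Corollary 3.** *If $H=\begin{pmatrix}0&X\\X^*&0\end{pmatrix}$ satisfies* (H), *then $d_{\rm H}(\operatorname{sp}X^*X,\ \Sigma_X\cup\mathcal Z_X)\to0$ in probability. In particular, $\sigma_{\min}^2$ and $\sigma_{\max}^2$ equal the minimum and maximum of $\Sigma_X\cup\mathcal Z_X$, up to errors that tend to $0$ in probability.*

Put $I(\beta)=\beta\log\beta-\beta+1$.

**Corollary 4.** *Let $A$ have i.i.d. Bernoulli$(p)$ entries, with $m/n\to y\in(0,1)$ and $np/\log n\to b\in(0,\infty)$. Let $\alpha=0$ if $b\le1$. Otherwise let $\alpha\in(0,1)$ solve $bI(\alpha)=1$. Then, in probability,*
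$$\frac{\sigma_{\min}(A-\mathbb EA)^2}{np}\longrightarrow\begin{cases}(1-\sqrt y)^2,&\alpha\ge1-\sqrt y,\\ \alpha\big(1-\frac y{1-\alpha}\big),&\alpha<1-\sqrt y.\end{cases}$$

In [13] the lower edge is treated under the additional assumptions $by>1$ and $byI(y^{-1/2})>1$. For $y\ge0.2$ these exclude the entire phase with lower outliers. That paper leaves open whether other mechanisms create outliers in the remaining range. Our proof shows that the columns of low degree account for all outlier locations below the bulk.

### 1.3 Method and credit

We let $H$ act on vector-valued functions of its own entries, and split it into a creation operator, its adjoint and a remainder. This Fock space viewpoint is classical in free probability. Bandeira, Kunisky, Nizić-Nikolac, Pesenti and Wang [8] recently used it to prove norm bounds for random matrices, and we claim no novelty for it.

The factorization (4.3) is modeled on the free case [18]. The function $\Phi_i$ appears for constant variances in [3]. The orthogonal decomposition and the use of random restrictions come from the analysis of functions on product spaces [19].

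There are two main new steps. The first is an exact cancellation, Lemma 5(c), which gives the Tracy–Widom scale without any symmetry assumption. The second is a random restriction argument, in Section 6, which reduces every outlier to a small Schur complement.

## 2. The creation operator

In this section $H$ is Hermitian as above, but (H) is not assumed.

Let $\mathcal H$ be the space of square integrable $\mathbb C^N$-valued functions of the entries, with $\langle f,h\rangle=\sum_i\mathbb E\,\overline{f_i}h_i$. Let $E_{ij}$ integrate out the variable indexed by the pair $\{i,j\}$. Put $Q_{ij}=1-E_{ij}$ and $E_i=\prod_jE_{ij}$. These are commuting orthogonal projections.

For a set $F$ of pairs, viewed as a graph with vertex set $V(F)$, put
$$f_F=\prod_{e\in F}Q_e\prod_{e\notin F}E_e\,f .$$
Then $f=\sum_Ff_F$ is an orthogonal decomposition. We say that $f$ has *degree at most $p$*, and write $f\in\mathcal H_p$, if $f_F=0$ whenever $|F|>p$. Polynomials of degree at most $p$ in the entries lie in $\mathcal H_p$. For $f\in\mathcal H_p$ we have $\sum_{i,j}\|Q_{ij}f\|^2\le2p\|f\|^2$.

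Define
$$(Lf)_i=\sum_jH_{ij}E_if_j,\qquad (L^*f)_j=\sum_iE_i[H_{ji}f_i],\qquad R=H-L-L^* .$$
The operator $L$ raises $|F|$ by exactly one, $L^*$ lowers it by one, and $R$ is self-adjoint.

**Lemma 5.** *Let $f\in\mathcal H_p$, and let $D$ be a deterministic diagonal matrix. Write $SD$ for the diagonal matrix with entries $\sum_is_{ji}D_i$.*

(a) *$\|(L^*DL-SD)f\|\le2ps_*\|D\|\|f\|$. If $D\ge0$, then $L^*DL\le SD$ on all of $\mathcal H$.*

(b) *$\|Rf\|\le6K\sqrt p\,\|f\|$. If every $F$ with $f_F\neq0$ has maximum degree at most $\Delta$, then $\|Rf\|\le(4\sqrt{ps_*}+K\Delta)\|f\|$.*

(c) *$L^*RL^2=0$.*

(d) *If $B$ is a deterministic $N\times k$ matrix, then $\|B^*Lf\|^2\le2s_*(k+p)\|B\|^2\|f\|^2$. Likewise $\|L^*Bu\|^2\le2s_*(k+p)\|B\|^2\|u\|^2$ for every $\mathbb C^k$-valued $u$ of degree at most $p$.*

*Proof.* (a) Independence of the entries in row $i$ gives
$$(L^*DLf)_j=\sum_is_{ij}D_iE_if_j .\tag{2.1}$$
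This implies the second claim. For the first, note that $(1-E_i)f_F=1_{i\in V(F)}f_F$ and $|V(F)|\le2p$.

(b) Since $E_{ij}H_{ij}E_{ij}=0$, we have $H_{ij}=H_{ij}E_{ij}+E_{ij}H_{ij}+Q_{ij}H_{ij}Q_{ij}$. Hence $R=J+J^*+R_0$, where
$$(Jf)_i=\sum_jH_{ij}(E_{ij}-E_i)f_j,\qquad(R_0f)_i=\sum_jQ_{ij}H_{ij}Q_{ij}f_j .$$
The function $(Jf)_i$ is the sum of the terms $H_{ij}f_{j,F}$ with $ij\notin F$ and $i\in V(F)$. Such a term lies in the component $F\cup\{ij\}$. That component receives at most $\deg_F(i)+1\le2\deg_F(i)$ terms. By Cauchy–Schwarz,
$$\|Jf\|^2\le\sum_{j,F}\sum_i2\deg_F(i)\,s_{ij}\|f_{j,F}\|^2\le4ps_*\|f\|^2 .$$
Since $J^*$ preserves $\mathcal H_p$, it satisfies the same bound by duality.

Finally, $R_0f_F=(H^Ff_F)_F$, where $H^F$ keeps only the entries of $H$ in $F$. The norm of $H^F$ is at most $K\sqrt{2|F|}$, and at most $K$ times the maximum degree of $F$. As $s_*\le K^2$, both claims follow.

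(c) Let $u=Lf$ and $v=Lh$, where $f$ is arbitrary and $h$ is in the range of $L$. Then $E_ih_i=0$ for all $i$.

Fix $i\ne j$, and put $\alpha=E_if_j$ and $\beta=E_jh_i$. The functions $\alpha$, $\beta$, $u_i-H_{ij}\alpha$ and $v_j-H_{ji}\beta$ do not depend on $H_{ij}$. Integrating out that variable gives
$$\langle u_i,H_{ij}v_j\rangle=\mathbb E\big[|H_{ij}|^2H_{ji}\big]\langle\alpha,\beta\rangle+s_{ij}\langle\alpha,v_j\rangle+s_{ij}\langle u_i,\beta\rangle .$$
The first term vanishes, because $\langle\alpha,\beta\rangle=\langle f_j,E_jE_ih_i\rangle=0$. Summing over $i,j$ and using (2.1),
$$\langle u,Hv\rangle=\langle L^*Lf,v\rangle+\langle u,L^*Lh\rangle=\langle u,(L+L^*)v\rangle .$$
Thus $\langle u,Rv\rangle=0$.

(d) Put $P=BB^*$. Then
$$\|B^*Lf\|^2=\sum_{i,j}P_{ij}\sum_{\alpha,\beta}\langle H_{i\alpha}E_if_\alpha,H_{j\beta}E_jf_\beta\rangle .$$
The terms with $i=j$ contribute at most $s_*\operatorname{Tr}P\,\|f\|^2$. For $i\ne j$ there are three cases.

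* The terms with $(\alpha,\beta)=(j,i)$ contribute at most $s_*\sum|P_{ij}|\|f_i\|\|f_j\|\le s_*\operatorname{Tr}P\,\|f\|^2$.
* If exactly one of $\alpha=j$ and $\beta=i$ holds, the term vanishes on integrating out $H_{ij}$.
* If neither holds, then $H_{i\alpha}E_i$ commutes with $E_jH_{\beta j}$. The inner product then equals $\langle\psi_j^{\beta\alpha},\psi_i^{\alpha\beta}\rangle$, where $\psi_i^{\alpha\beta}=1_{\beta\ne i}E_i[H_{\alpha i}f_\beta]$.

The off-diagonal part of $P$ has norm at most $\|B\|^2$, since it is a difference of two positive matrices of norm at most $\|B\|^2$. Also $\|\psi_i^{\alpha\beta}\|^2\le s_*\|Q_{i\alpha}f_\beta\|^2$. So the third case contributes at most
$$\|B\|^2\sum_{i,\alpha,\beta}\|\psi_i^{\alpha\beta}\|^2\le2ps_*\|B\|^2\|f\|^2 .$$
As $\operatorname{Tr}P\le k\|B\|^2$, the first claim follows. The second follows by duality, because $L^*Bu\in\mathcal H_p$. ∎

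## 3. Proof of Theorem 1

We first reduce to the case where all column variance sums equal one number $c^2$, with $c\ge r$.

For (1.2), append rows that each contain a single nonzero entry, an independent random sign times a number at most $\min(K,r)$. Do this until all column sums equal $c_+^2$. This leaves $m$ unchanged and does not decrease $\sigma_{\max}$.

For (1.3), multiply each column by a number in $(0,1]$ so that its variance sum becomes $c_-^2$. This does not increase $\sigma_{\min}$. Both operations preserve the bounds $K$ and $r$.

**Lemma 6.** *If $v$ is $\mathbb C^m$-valued, has degree at most $q\ge1$, and $\|v\|=1$, then*
$$\big|\,\|Xv\|-c\,\big|\le r+C\min(K\sqrt q,\ K^2q/r).$$

*Proof.* Apply Section 2 to $H=\begin{pmatrix}0&X\\X^*&0\end{pmatrix}$. Write $cL_1$ for the part of $L$ mapping column coordinates to row coordinates, and $rL_2$ for the other part. By Lemma 5(a), $L_1$ and $L_2$ are contractions, and
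$$Xv=cL_1v+rL_2^*v+Rv .$$
Put $\delta=6K\sqrt{q+1}$. By Lemma 5, $R$ has norm at most $\delta$ on $\mathcal H_{q+1}$, and
$$c^2\|L_1v\|^2\ge c^2-\delta^2,\qquad\langle RL_1v,L_2L_1v\rangle=0.\tag{3.1}$$
The triangle inequality gives $|\|Xv\|-c|\le r+2\delta$. It remains to prove the bound with $C\delta^2/r$ in place of $2\delta$.

*Upper bound.* We may assume $Xv\neq0$. Let $u=Xv/\|Xv\|$, $\alpha=\|u-L_1v\|$ and $\beta=\|v-L_2u\|$. Then
$$\operatorname{Re}\langle u,L_1v\rangle\le1-\alpha^2/2,\qquad\operatorname{Re}\langle L_2u,v\rangle\le1-\beta^2/2 .$$
By (3.1),
$$|\langle u,Rv\rangle|=|\langle u-L_1v,Rv\rangle+\langle RL_1v,v-L_2L_1v\rangle|\le\delta(2\alpha+\beta).$$
Therefore
$$\|Xv\|\le c+r-\tfrac12c\alpha^2-\tfrac12r\beta^2+\delta(2\alpha+\beta)\le c+r+3\delta^2/r .$$

*Lower bound.* Now let $\beta=\|v+L_2L_1v\|$. Then $\operatorname{Re}\langle L_2L_1v,v\rangle\ge-1+\beta^2/2$, and $|\langle L_1v,Rv\rangle|\le\delta\beta$ by (3.1). Hence
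$$\|Xv\|\ge\operatorname{Re}\langle L_1v,Xv\rangle\ge c-\delta^2/c-r+\tfrac12r\beta^2-\delta\beta\ge c-r-2\delta^2/r.\qquad∎$$

Let $\mu$ be the expected empirical spectral measure of $X^*X$. Put
$$k=\Big\lfloor\frac{t(r+t)}{C_1K^2}\Big\rfloor,\qquad x_+=c+r+t/2,\qquad x_-=(c-r-t/2)_+ .$$
Here $C_1$ is a universal constant, large enough that the error term in Lemma 6 is at most $t/2$ for $q=2k$. If $k=0$ the theorem is trivial, so assume $k\ge1$.

Let $\varphi$ be a polynomial of degree at most $k$. Applying Lemma 6 to each column of $\varphi(X^*X)$ gives
$$x_-^2\int|\varphi|^2d\mu\le\int\lambda|\varphi(\lambda)|^2\mu(d\lambda)\le x_+^2\int|\varphi|^2d\mu .$$
Let $\mathsf J$ be the compression of multiplication by $\lambda$ to the polynomials of degree at most $k$ in $L^2(\mu)$. Its spectrum lies in $[x_-^2,x_+^2]$, and $\varphi(\mathsf J)1=\varphi$. Hence
$$\int|\varphi|^2d\mu\le\max_{[x_-^2,x_+^2]}|\varphi|^2 .$$
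The Chebyshev polynomials satisfy
$$\mathsf T_k(1+u^2/2)\ge\tfrac12(1+u)^k\ge\tfrac12e^{ku/2}\qquad(0\le u\le1).\tag{3.2}$$
Take $\varphi$ to be $\mathsf T_k$ rescaled to $[x_-^2,x_+^2]$. By Markov's inequality, the probability that $X^*X$ has an eigenvalue at distance at least $u^2(x_+^2-x_-^2)/4$ from this interval is at most $4me^{-ku}$.

If $\sigma_{\max}\ge c+r+t$, the distance is at least $tx_+$. Also $x_+^2-x_-^2\le4x_+(r+t)$. Taking $u^2=t/(r+t)$ proves (1.2).

For (1.3) we may assume $t\le c-r$. If $\sigma_{\min}\le c-r-t$, the distance is at least $t(c-r)/4$. Also $x_+^2-x_-^2\le4c(r+t)$. So we can take
$$u^2=\frac{t(c-r)}{4c(r+t)} .$$
Considering $r\le c/2$ and $r>c/2$ separately shows that $(r+t)(c-r)/c\ge(r'+t)/4$. This proves (1.3). ∎

## 4. The Dyson equation and the existence of eigenvalues

In Sections 4–7 we assume (H) and write $\ell=\log N$. After increasing $K$, we may assume that $K^2\ell$ is a positive constant. All other constants may depend on it. Then $s_*=o(K^2)$.

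Theorem 1, applied to the upper triangular part of $H$, gives
$$\mathbb P(\|H\|>4+t)\le CNe^{-\ell t^2/C}.\tag{4.1}$$
Fix a constant $\kappa$ for which this yields $\mathbb P(\|H\|>\kappa)\le N^{-3}$.

For $z\in\mathbb C\setminus\Sigma$ put
$$w_i(z)=\int|z-t|^{-2}\mu_i(dt),\qquad\omega(z)=1+\max_iw_i(z).$$
Equation (1.4) extends to real $z\notin\Sigma$ by continuity. Taking imaginary parts in (1.4), and again using continuity, we get
$$w_i=|g_i|^2\big(1+(Sw)_i\big).\tag{4.2}$$

A *truncation* $H^\circ$ of $H$ is obtained by passing to a principal submatrix and setting a deterministic symmetric set of entries to zero. Its *loss* is the largest total variance removed from a retained row. The vectors $g$ and $w$ always refer to the original $S$, and are restricted to the retained indices.

**Lemma 7.** *Let $\operatorname{dist}(z,\Sigma)\ge\epsilon$, and let $L,R$ be the operators of a truncation $H^\circ$. Then $\|(gL)^j\|+\|(L^*g)^j\|\le C_\epsilon e^{-j/C_\epsilon}$ for all $j\ge0$. In particular, $1-gL$ and $1-L^*g$ have inverses bounded in terms of $\epsilon$. Moreover,*
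$$z-a-H^\circ=(1-L^*g)\,g^{-1}(1-gL)+\mathcal E,\tag{4.3}$$
*where $\|\mathcal Ev\|\le\epsilon^{-1}(\mathrm{loss}+2ps_*)\|v\|+\|Rv\|$ for $v\in\mathcal H_p$.*

*Proof.* Put $\|f\|_w^2=\sum_i(1+(Sw)_i)\|f_i\|^2$. Then $\|f\|^2\le\|f\|_w^2\le\omega\|f\|^2$, and $\omega\le1+\epsilon^{-2}$. By (4.2) and Lemma 5(a),
$$\|gLf\|_w^2=\sum_iw_i\|(Lf)_i\|^2\le\sum_j(Sw)_j\|f_j\|^2\le(1-1/\omega)\|f\|_w^2 .$$
The same holds for $\bar gL=(L^*g)^*$. This proves the first claim.

By (1.4), identity (4.3) holds with $\mathcal E=Sg-L^*gL-R$. Now use Lemma 5(a) and $|g_i|\le1/\epsilon$. ∎

**Lemma 8.** *Fix $\epsilon,\delta>0$.*

(a) *Uniformly in $x\in\Sigma$, we have $\mathbb P(\operatorname{dist}(x,\operatorname{sp}M)>\delta)\to0$.*

(b) *Uniformly in real $x$ with $\operatorname{dist}(x,\Sigma)\ge\epsilon$, in $i$, and in values of row $i$ of $H$ with Euclidean norm at most $\kappa$,*
$$\mathbb P\big(\operatorname{dist}(x,\operatorname{sp}M)>|\Phi_i(x)|+\delta\ \big|\ \text{row }i\big)\to0 .$$

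*Proof.* We first construct trial vectors. Let $H^\circ$ be either $H$, or $H$ with one row and the corresponding column deleted. Its loss is at most $s_*$. Let $\operatorname{dist}(z,\Sigma)$ be bounded below, and let $b$ be a deterministic vector of bounded norm. Put
$$q=\lceil\sqrt\ell\,\rceil,\qquad v=\sum_{j<q}(gL)^jgb\in\mathcal H_q .$$
Then $\|v\|=O(1)$ and $g^{-1}(1-gL)v=b-L(gL)^{q-1}gb$. Also $L^*gb=0$, since $gb$ is deterministic. Lemma 7 and Lemma 5(b),(d) therefore give
$$\|(z-a-H^\circ)v-b\|=o(1),\qquad\|b^*v-b^*gb\|=o(1).\tag{4.4}$$

For (b), condition on row $i$ and delete it. Let $b$ be column $i$ of $H$ without its diagonal entry, and let $z=x$. By (4.4), $(x-M)(e_i+v)=\Phi_i(x)e_i+o(1)$ in conditional $L^2$. Since $|e_i+v|\ge1$ pointwise, (b) follows.

For (a), we first show that
$$\omega(x+\mathrm it)\ge(5t)^{-2/5}\qquad(x\in\Sigma,\ t>0).\tag{4.5}$$
Let $\partial$ be a unit directional derivative in the upper half-plane. We have $|\partial g_i|\le w_i$ and $|g_i|^2\le w_i$. Differentiating (4.2) gives
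$$|\partial w_i|\le|g_i|^2\big(2\omega^{5/2}+(S|\partial w|)_i\big).$$
Let $\beta=\max_i|\partial w_i|/w_i$. At a maximizing index,
$$\beta(1+(Sw)_i)\le2\omega^{5/2}+\beta(Sw)_i ,$$
so $\beta\le2\omega^{5/2}$. It follows that $\omega^{-5/2}$ is $5$-Lipschitz on the upper half-plane.

If $\omega$ were bounded near $x$, then $\operatorname{Im}g_i(z)=O(\operatorname{Im}z)$ there for all $i$. Stieltjes inversion would give $x\notin\Sigma$. So $\omega$ is unbounded near $x$, and (4.5) follows.

Now fix $t>0$, let $z=x+\mathrm it$, and choose $i$ maximizing $w_i(z)$. By (4.4) with $H^\circ=H$ and $b=e_i$, we have $(z-M)^{-1}_{ii}=g_i(z)+o(1)$ in $L^2$. Thus
$$\operatorname{dist}(x,\operatorname{sp}M)^{-2}\ge-t^{-1}\operatorname{Im}(z-M)^{-1}_{ii}\ge(5t)^{-2/5}-1-o_{\mathbb P}(1).$$
Taking $t$ small proves (a). ∎

## 5. Small submatrices

From now on, $k=\lfloor\ell^{4/5}\rfloor$. We call a probability *negligible* if it is $O(N^{-j})$ for every fixed $j$. All estimates below are uniform over matrices satisfying (H) with the given bounds $K$ and $s_*$.

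**Lemma 9.** *Let $D$ be a deterministic real diagonal matrix with $\|D\|\le1$, and let $Y$ be the off-diagonal part of $HDH$. Fix $\delta>0$. With probability $1-O(N^{-3})$, we have $\|H\|\le\kappa$ and*
$$\|H_{TT}\|+\|Y_{TT}\|\le3\delta\qquad\text{for all }T\text{ with }|T|\le k .$$

*Proof.* **Linear forms.** Let $\xi$ be real and centered, with $|\xi|\le K$ and $\mathbb E\xi^2\le s_*$. Put $u=\frac12\log(K^2/s_*)$, which tends to infinity. Considering $|\lambda|K\ge u$ and $|\lambda|K<u$ separately,
$$\log\mathbb Ee^{\lambda\xi}\le\min\big(|\lambda|K,\ \lambda^2s_*e^{|\lambda|K}\big)\le\lambda^2K^2/u .$$
Here $K^2/u=o(1/\ell)$. So a linear form in the entries whose coefficients have bounded Euclidean norm exceeds a fixed positive number in modulus with negligible probability.

**A fixed set.** Let $|U|\le2k$. We claim that
$$\mathbb P\big(\|H\|\le\kappa+1,\ \|H_{UU}\|+\|Y_{UU}\|>\delta\big)\ \text{ is negligible.}\tag{5.1}$$
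For $H_{UU}$, use the bound on linear forms and a net of the unit sphere of size $e^{O(k)}=N^{o(1)}$.

The matrix $Y_{UU}$ is four times the average, over ordered partitions $U=U_1\sqcup U_2$, of the blocks $(HDH)_{U_1U_2}$ extended by zero. Up to an error of norm at most $\|H_{UU}\|^2$, such a block equals $H_{U_1U^c}DH_{U^cU_2}$. The two random factors are independent. Condition on the first, which we may assume has norm at most $\kappa+1$. The bound on linear forms, with a union bound over nets and partitions, proves (5.1).

**Connected sets.** Define a graph $\Gamma$ by joining $i\neq j$ if $|H_{ij}|>\ell^{-2}$ or $(S^2)_{ij}>\ell^{-6}$. Its edges are independent, and its expected degrees are at most $\ell^4+\ell^6$. Adding one leaf at a time shows that the expected number of subtrees of $\Gamma$ with at most $2k$ vertices is at most
$$2kN(4k\ell^6)^{2k}=N^{1+o(1)} .$$
Let $\mathsf t$ be a tree on a set $U$ with $|U|\le2k$, and let $H^{\mathsf t}$ be $H$ with the entries on $\mathsf t$ set to zero. This matrix is independent of the event $\{\mathsf t\subset\Gamma\}$, and $\|H-H^{\mathsf t}\|\le2K\sqrt k=o(1)$.

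Apply (5.1) to $H^{\mathsf t}$, multiply by $\mathbb P(\mathsf t\subset\Gamma)$, and sum over $\mathsf t$. Outside an event of negligible probability, $\|H\|\le\kappa$ then implies that $\|H_{UU}\|+\|Y_{UU}\|\le2\delta$ for all $\Gamma$-connected $U$ with $|U|\le2k$.

**Distant pairs.** Fix $i\ne j$ with $(S^2)_{ij}\le\ell^{-6}$, and put
$$\xi_v=D_vH_{iv}H_{vj}\,1\{\min(|H_{iv}|,|H_{vj}|)\le\ell^{-2}\}.$$
These variables are independent, with $|\xi_v|\le K\ell^{-2}$ and $\sum_v\mathbb E|\xi_v|^2\le\ell^{-6}$. Since $H_{iv}H_{vj}$ is centered,
$$\sum_v|\mathbb E\xi_v|\le\ell^4(S^2)_{ij}\le\ell^{-2}.$$
Bernstein's inequality gives $\mathbb P(|\sum_v\xi_v|>1/\ell)\le4e^{-\ell^{3/2}/C}$.

If $i$ and $j$ are at $\Gamma$-distance greater than $2$, then $Y_{ij}=\sum_v\xi_v$. So, outside an event of negligible probability, all such pairs satisfy $|H_{ij}|,|Y_{ij}|\le1/\ell$.

**Conclusion.** Split $T$ into the classes of the equivalence relation generated by having $\Gamma$-distance at most $2$. Each class lies in a connected set with at most $2k$ vertices. The entries between different classes contribute at most $k/\ell=o(1)$ to each of the two norms. So each norm is at most $2\delta+o(1)$. Replacing $\delta$ by $\delta/2$ finishes the proof. ∎

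## 6. Counting outliers

**Proposition 10.** *Fix $\epsilon,\delta>0$. There are constants $\tau>0$ and $C$ such that, uniformly in $|x|\le\kappa+4$ with $\operatorname{dist}(x,\Sigma)\ge\epsilon$,*
$$\mathbb E\,\#\{\text{eigenvalues of }M\text{ in }[x-\tau,x+\tau]\}\le C\Lambda+o(1),\qquad\Lambda:=\sum_i\mathbb P(|\Phi_i(x)|\le2\delta).$$

We will use test functions of degree $p=O(\ell)$. For these, Lemma 5(b) shows that $R$ is small unless $F$ has a vertex of large degree. A small random sample of the pairs detects all such vertices. We then condition on their rows and take a Schur complement.

*Proof.* Write $g=g(x)$, which is real. The degree $p=O(\ell)$ is chosen in Step 4. In Steps 1–3, the constants $C$ depend on $\epsilon,\delta,\kappa$ but **not** on $p/\ell$. Terms written $o(1)$ or $O(1)$ may depend on the bound for $p/\ell$.

Let $W$ be a set of pairs, fixed for now. Let $\tilde H$ be $H$ with the entries in $W$ set to zero, and put
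$$\tilde M=a+\tilde H,\qquad\tilde\Phi_i=x-a_i-\sum_j|\tilde H_{ij}|^2g_j .$$
Let $\Pi$ be the coordinate projection onto $\{i:|\tilde\Phi_i|\le\delta\}$. For $|T|\le k$ put
$$B=\tilde H_{T^cT},\qquad\Theta=(x-\tilde M)_{TT}-B^*gB .$$
Let $\epsilon_N=(\log\ell)^{-1/2}$, and let $\mathcal G_T$ be the event that
$$\|B\|\le\kappa,\qquad\|\Theta-\operatorname{diag}(\tilde\Phi_i)_{i\in T}\|\le\delta/2,\qquad\max_i\sum_{j:\,ij\in W}s_{ij}\le\epsilon_N .$$
It is determined by $W$ and the rows of $\tilde H$ in $T$. Put $\mathcal G=\bigcap_{|T|\le k}\mathcal G_T$.

**Step 1: a Schur complement estimate.** Fix $T$ with $|T|\le k$. Let $f=f'+f''$ with $f',f''\in\mathcal H_p$. Suppose that in every $F$ with $f'_F\ne0$, all vertices outside $T$ have degree at most $\ell^{1/3}$. We claim that
$$\|1_{\mathcal G_T}f\|^2\le C\|(x-\tilde M)f\|^2+C\|\Pi f\|^2+o(1)\|f\|^2+O(1)\|f''\|^2.\tag{6.1}$$

Condition on all entries whose pair lies in $W$ or meets $T$, and suppose that $\mathcal G_T$ holds. For the rest of this step, norms are conditional $L^2$ norms. Conditioning only deletes edges from each $F$, so the degree assumptions remain valid.

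The matrices $B$ and $\Theta$ are now deterministic. The matrix $H^\circ=\tilde H_{T^cT^c}$ is a truncation with loss at most $ks_*+\epsilon_N=o(1)$. Let $L$ and $\mathcal E$ be its operators.

Write $f=(u,v)$ according to $T$ and $T^c$, and $(x-\tilde M)f=(h_1,h_2)=h$. We have $(k+p)s_*=o(1)$, $K\ell^{1/3}=o(1)$ and $K\sqrt p=O(1)$. Lemma 7 and Lemma 5(b),(d) therefore give
$$e:=\|\mathcal Ev\|+\|L^*gBu\|+\|B^*gLv\|\le o(1)\|f\|+O(1)\|f''\| .$$
The second block equation is $(x-a-H^\circ)v=Bu+h_2$. By (4.3), it can be written as
$$(1-L^*g)\big[g^{-1}(1-gL)v-Bu\big]=h_2-\mathcal Ev+L^*gBu .$$
By Lemma 7, $\|(1-gL)v-gBu\|\le C(\|h\|+e)$. Applying $(1-gL)^{-1}$, and separately $B^*$, we obtain
$$\|v\|\le C(\|u\|+\|h\|+e),\qquad\|B^*v-B^*gBu\|\le C(\|h\|+e).$$
The first block equation is $(x-\tilde M)_{TT}u-B^*v=h_1$. It now yields $\|\Theta u\|\le C(\|h\|+e)$. By the definitions of $\Pi$ and $\mathcal G_T$,
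$$\delta\|u\|\le\|\operatorname{diag}(\tilde\Phi_i)u\|+\delta\|\Pi f\|\le\|\Theta u\|+\tfrac\delta2\|u\|+\delta\|\Pi f\| .$$
Hence $\|f\|\le C(\|h\|+\|\Pi f\|+e)$. Squaring and integrating over $\mathcal G_T$ proves (6.1).

**Step 2: choosing $T$.** Let $f\in\mathcal H_p$ be arbitrary. For $U\subset W$, put
$$f^U=\sum_{F:\,F\cap W=U}f_F=\prod_{e\in U}Q_e\prod_{e\in W\setminus U}E_e\,f .$$
The maps $f\mapsto f^U$ are mutually orthogonal projections that sum to the identity. They act only on the variables in $W$, so they commute with $\tilde M$, $\Pi$ and $1_{\mathcal G}$.

Call $F$ *bad* if $|F\cap W|>k/2$, or if some vertex outside $V(F\cap W)$ has $F$-degree greater than $\ell^{1/3}$. Let $f_{\rm bad}=\sum_{F\text{ bad}}f_F$.

If $|U|\le k/2$, apply (6.1) to $f^U$, with $T=V(U)$ and $f''=(f_{\rm bad})^U$. If $|U|>k/2$, then $f^U=(f_{\rm bad})^U$. Summing over $U$ gives
$$\|1_{\mathcal G}f\|^2\le C\|(x-\tilde M)f\|^2+C\|\Pi f\|^2+o(1)\|f\|^2+O(1)\|f_{\rm bad}\|^2.\tag{6.2}$$

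**Step 3: averaging over $W$.** Put each pair in $W$ with probability $\theta=\ell^{-1/4}$, independently of the other pairs and of $H$. For $|F|\le p$,
$$\mathbb P(F\text{ is bad})\le2\theta p/k+2p(1-\theta)^{\ell^{1/3}}=o(1).$$
So $\mathbb E_W\|f_{\rm bad}\|^2=o(1)\|f\|^2$ if $f$ does not depend on $W$.

For fixed $H$ and a fixed vector $y$,
$$\mathbb E_W|(H-\tilde H)y|^2=\theta^2|Hy|^2+\theta(1-\theta)\sum_{i,j}|H_{ij}|^2|y_j|^2\le\theta\|H\|^2|y|^2 .$$
Averaging (6.2) over $W$ therefore gives
$$\|f\|^2\le C_0\|(x-M)f\|^2+C_0\,\mathbb E\big[|\Pi f|^2+1_{\mathcal G^c}|f|^2+\theta\|H\|^2|f|^2\big]\tag{6.3}$$
for all $f\in\mathcal H_p$ and large $N$. Here $C_0$ does not depend on $p/\ell$, and $\mathbb E$ is taken over both $H$ and $W$.

We need two more estimates. By Chernoff's bound, a sum of independent variables in $[0,K^2]$ with total mean at most $\theta$ exceeds $\epsilon_N$ with probability at most $(\mathrm e\theta/\epsilon_N)^{\epsilon_N/K^2}$. This is negligible. It applies to both $\sum_{j:\,ij\in W}s_{ij}$ and $\sum_{j:\,ij\in W}|H_{ij}|^2$. In particular, $\max_i|\tilde\Phi_i-\Phi_i(x)|\le\delta$ outside an event of negligible probability.

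Under the joint law of $H$ and $W$, the matrix $\tilde H$ satisfies (H), so Lemma 9 applies to it with $D=\epsilon g$. If $\tilde Y$ is the off-diagonal part of $\tilde Hg\tilde H$, then
$$\Theta-\operatorname{diag}(\tilde\Phi_i)_{i\in T}=-\tilde H_{TT}-\tilde Y_{TT}+\tilde H_{TT}\,g\,\tilde H_{TT} .$$
We conclude that
$$\mathbb P(\mathcal G^c)=O(N^{-3}),\qquad\mathbb E\operatorname{rank}\Pi\le\Lambda+o(1).\tag{6.4}$$

**Step 4: the test function.** Choose $\tau\in(0,1)$ with $9C_0\tau^2\le1/2$. Let $\kappa'\ge3$ be a constant to be fixed below, and put $q=\lceil4\kappa'\ell/\tau\rceil$. Define
$$\chi(s)=\mathsf T_q\Big(1+\frac{\tau^2-s^2}{4\kappa'^2}\Big)^2,\qquad\varphi(t)=\int_{t-2\tau}^{t+2\tau}\chi\ \Big/\int_{-2\kappa'}^{2\kappa'}\chi .$$
We have $\chi\le1$ for $\tau\le|s|\le2\kappa'$. By (3.2), $\chi\ge N^2/4$ for $|s|\le\tau/2$. Thus $\varphi$ is a polynomial of degree at most $p:=4q$, and for large $N$:

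* $0\le\varphi\le1$ on $[-\kappa',\kappa']$;
* $\varphi\ge1/2$ on $[-\tau,\tau]$;
* $\varphi(t)=O(N^{-2})$ for $3\tau\le|t|\le\kappa'$.

For $|t|\ge\kappa'$, the extremal property of Chebyshev polynomials gives
$$\varphi(t)^2\le(2|t|/\kappa')^{2p}\le e^{C\ell|t|/\tau},$$
with $C$ universal. The exponent in (4.1) is quadratic in $t$. So we can fix $\kappa'$ large enough that
$$\mathbb E\big[1\{\|M-x\|>\kappa'\}\,(1+\|H\|^2)\operatorname{Tr}\varphi(M-x)^2\big]=o(1).\tag{6.5}$$

Put $\mathcal N=\mathbb E\operatorname{Tr}\varphi(M-x)^2$. Apply (6.3) to each column of $\varphi(M-x)$ and sum. By (6.5), we may restrict the right-hand side to the event $\|M-x\|\le\kappa'$, at a cost $o(1)$. On that event $\|\varphi(M-x)\|\le1$.

Using (6.4), the four terms on the right are at most $C_0$ times
$$9\tau^2\mathcal N+o(1),\qquad\Lambda+o(1),\qquad O(N^{-2}),\qquad O(\theta)\,\mathcal N,$$
respectively. Hence $\mathcal N\le3C_0\Lambda+o(1)$. The expected number of eigenvalues in $[x-\tau,x+\tau]$ is at most $4\mathcal N$. ∎

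## 7. Proof of Theorem 2

Fix $\epsilon>0$, put $\delta=\epsilon/4$, and take $\tau$ from Proposition 10. Let $|x|\le\kappa+4$ with $\operatorname{dist}(x,\Sigma)\ge\epsilon$, and put $\Psi(x)=\min_i|\Phi_i(x)|$. We show that, uniformly in such $x$,
$$\mathbb P\big(\Psi(x)\le\delta,\ \operatorname{dist}(x,\operatorname{sp}M)>2\delta\big)\to0,\tag{7.1}$$
$$\mathbb P\big(\Psi(x)>3\delta,\ \operatorname{dist}(x,\operatorname{sp}M)\le\tau\big)\to0.\tag{7.2}$$

We use Finner's inequality [16]: if events $A_i$ depend on independent variables, and each variable affects at most two of them, then $\mathbb P(\bigcap A_i)\le\prod\mathbb P(A_i)^{1/2}$. Each entry of $H$ affects at most two of the $\Phi_i$. So for every index set $\mathcal I$ and every $\beta>0$,
$$\mathbb P\big(|\Phi_i(x)|>\beta\text{ for all }i\in\mathcal I\big)\le\exp\Big(-\frac12\sum_{i\in\mathcal I}\mathbb P(|\Phi_i(x)|\le\beta)\Big).\tag{7.3}$$

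*Proof of (7.1).* Fix $t>0$. Choose $\mathcal I$ so that $\sum_{i\in\mathcal I}\mathbb P(|\Phi_i(x)|\le\delta)\le t+1$, and so that either this sum is at least $t$ or $\mathcal I=[N]$. By (7.3) and Lemma 8(b), the probability in (7.1) is at most
$$e^{-t/2}+N^{-3}+(t+1)\,o(1).$$
Let $N\to\infty$ and then $t\to\infty$.

*Proof of (7.2).* Let $i$ attain the minimum in $\Psi(x)$. Replacing an entry $H_e$ by an independent copy $H_e'$ can increase $\Psi(x)$ only if $i\in e$. The square of the increase is then at most $\epsilon^{-2}K^2(|H_e|^2+|H_e'|^2)$. The Efron–Stein inequality and (4.1) give
$$\operatorname{Var}\Psi(x)\le\epsilon^{-2}K^2(\mathbb E\|H\|^2+1)\to0 .$$
Suppose (7.2) fails along a subsequence. Then $\mathbb P(\Psi(x)>3\delta)$ is bounded below, so the variance bound gives $\mathbb P(\Psi(x)>2\delta)\to1$. By (7.3), $\Lambda\to0$. Proposition 10 then gives $\mathbb P(\operatorname{dist}(x,\operatorname{sp}M)\le\tau)\to0$, a contradiction.

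*Conclusion.* Assume $\|H\|\le\kappa$. Then $\operatorname{sp}M$, $\Sigma$ and $\mathcal Z$ all lie in $[-\kappa-4,\kappa+4]$. The derivative
$$\Phi_i'=1+\sum_j|H_{ij}|^2w_j$$
is at least $1$ off $\Sigma$. It is at most $1+\kappa^2/\epsilon^2$ at distance at least $\epsilon$ from $\Sigma$.

Take a finite grid in $[-\kappa-4,\kappa+4]$ with mesh at most $\min\{\tau,\ \delta/(1+\kappa^2/\epsilon^2)\}$. Apply (7.1) and (7.2) at the grid points at distance at least $\epsilon$ from $\Sigma$. Apply Lemma 8(a) on an $\epsilon$-net of $\Sigma$ of bounded size. With probability tending to one, the following statements all hold.

* An eigenvalue at distance at least $2\epsilon$ from $\Sigma$ has a neighboring grid point $x$ with $\Psi(x)\le3\delta<\epsilon$. Since $\Phi_i'\ge1$, there is a point of $\mathcal Z$ within $3\delta$ of $x$.
* A point of $\mathcal Z$ at distance at least $2\epsilon$ from $\Sigma$ has a neighboring grid point $x$ with $\Psi(x)\le\delta$. So there is an eigenvalue within $2\delta$ of $x$.
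* Every point of $\Sigma$ is within $2\epsilon$ of an eigenvalue.

Hence $d_{\rm H}(\operatorname{sp}M,\Sigma\cup\mathcal Z)\le4\epsilon$. This proves the first assertion.

Now suppose that the entries are in fact bounded by $o(\ell^{-1/2})$. At the grid points above, $\mathbb E\Phi_i(x)=1/g_i(x)$ has modulus at least $\epsilon$. Bernstein's inequality and a union bound show that, with high probability, $\Psi(x)>\delta$ at all of them. Then $\mathcal Z$ lies within $2\epsilon$ of $\Sigma$, which proves the second assertion. ∎

## 8. Rectangular matrices

*Proof of Corollary 3.* First solve (1.4) with $a=0$. The measures $\mu_v$ are symmetric, so the solution has the form $zh_v(z^2)$. Here $h_v(\lambda)=\int(\lambda-t)^{-1}\nu_v(dt)$, and $\nu_v$ is the image of $\mu_v$ under squaring. For every row or column index $v$,
$$1/h_v=\lambda\big(1-(Sh)_v\big).$$
Putting $u_i=\lambda h_i$ for rows $i$ gives (1.5).

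The quantities $\lambda h_v-1=\lambda h_v(Sh)_v$ have the same sum over rows as over columns. Hence
$$\sum_it\,\nu_i(dt)=\sum_jt\,\nu_j(dt).\tag{8.1}$$
In particular, $u_i=1+\int t(\lambda-t)^{-1}\nu_i(dt)$ is analytic off $\Sigma_X$.

Now take $a=1$ on columns and $a=-1$ on rows. Then $M^2=1+H^2$, and
$$\operatorname{sp}M\cap(-1,\infty)=\{\sqrt{1+\lambda}:\lambda\in\operatorname{sp}X^*X\}.$$
By substitution, $g_v(z)=(z+a_v)h_v(z^2-1)$ satisfies (1.4). It is the transform of the probability measure obtained from $\nu_v$ by sending $t$ to $\pm\sqrt{1+t}$ with weights $\frac12(1\pm a_v/\sqrt{1+t})$. So it is the solution of (1.4). By (8.1),
$$\Sigma\cap(-1,\infty)=\{\sqrt{1+\lambda}:\lambda\in\Sigma_X\}.$$
For $x>-1$ outside $\Sigma$, and $\lambda=x^2-1$, columns $j$ and rows $i$ satisfy
$$\Phi_j(x)=\frac{\lambda-\sum_i|X_{ij}|^2u_i(\lambda)}{x+1},\qquad\Phi_i(x)=(x+1)\Big(1-\sum_j|X_{ij}|^2h_j(\lambda)\Big).$$
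These do not vanish for $|x|<1$, since then $\lambda<0$ and $h_j<0<u_i$.

Thus both $\operatorname{sp}M$ and $\Sigma\cup\mathcal Z$ avoid $(-1,1)$, and Theorem 2 applies to their positive parts separately. These sets are bounded by $\kappa+4$ with high probability. Applying the map $x\mapsto x^2-1$ proves the corollary. ∎

*Proof of Corollary 4.* Take $X=(A-\mathbb EA)/\sqrt{np(1-p)}$, which satisfies (H). The claimed limit is continuous in $y$ and $\alpha$, so we may write $y$ for $m/n$.

The system (1.5) is the Marčenko–Pastur equation: $1/h=\lambda-u$ and $1/u=1-yh$. Hence $\Sigma_X=[(1-\sqrt y)^2,(1+\sqrt y)^2]$. Off $\Sigma_X$, the function $\zeta=u-1$ is determined by
$$\lambda=(1+\zeta)(1+y/\zeta),\qquad|\zeta|<\sqrt y .$$
On $[0,(1-\sqrt y)^2)$ we have $h<0$, so no row equation has a solution there. On this interval $\zeta$ decreases from $-y$ to $-\sqrt y$. Therefore $\lambda/u=1+y/\zeta$ increases from $0$ to $1-\sqrt y$.

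It follows that a column of squared norm $\alpha_j$ contributes a point of $\mathcal Z_X$ below $\Sigma_X$ exactly when $\alpha_j<1-\sqrt y$. That point is
$$\alpha_j\Big(1-\frac y{1-\alpha_j}\Big),$$
which is increasing in $\alpha_j$ on this range.

Finally, $\alpha_j=(1+o(1))D_j/(np)+o(1)$, where the column degrees $D_j$ are independent binomial variables. For fixed $0<\beta<1$, the standard binomial tail estimate gives
$$\mathbb P(D_j\le\beta np)=n^{-bI(\beta)+o(1)} .$$
Hence $\min_j\alpha_j\to\alpha$ in probability, and Corollary 3 completes the proof. ∎
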